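\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\parskip\medskipamount
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Diag}{Diag}

\begin{document}

\title{Caputo's spectral-gap conjecture for all hypergraphs\\ without small edges}
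\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Caputo conjectured that the block shuffle on any weighted hypergraph has the same spectral gap as a single card. For graphs, this is Aldous' conjecture, proved by Caputo, Liggett and Richthammer. We prove Caputo's conjecture whenever every hyperedge has at least $k_0$ vertices, where $k_0$ is a universal constant. The weights, sizes and intersections of the hyperedges are otherwise arbitrary, and we also identify all the slowest eigenfunctions. As a consequence, the identity holds on every weighted hypergraph once each vertex carries at least $k_0/2$ cards. The proof uses neither induction on the number of vertices nor the octopus inequality.
\end{abstract}

\section{Introduction}

The block shuffle is the heat-bath dynamics for a uniform random permutation. Place $n$ distinct cards on a set $V$ of $n$ sites, so that the state space $\Omega$ consists of all bijections $\sigma\colon\{1,\dots,n\}\to V$. The model is determined by non-negative rates $\alpha=(\alpha_A\colon A\subseteq V)$: at rate $\alpha_A$, the cards lying in $A$ are rearranged uniformly at random. We call $A$ a \emph{block} if $\alpha_A>0$. The generator is
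\begin{equation}
\cL f=\sum_A\alpha_A(S_Af-f),\qquad (S_Af)(\sigma):=\frac1{|A|!}\sum_{\pi\in\mathrm{Sym}(A)}f(\pi\sigma).
\end{equation}
It is reversible for the uniform law on $\Omega$, and its spectral gap is
\begin{equation}
\lambda(\textsc{bs}(\alpha)):=\min_{f\text{ non-constant}}\frac{-\langle f,\cL f\rangle}{\Var(f)}.
\end{equation}
Each card performs a random walk, which jumps from $x$ to $y$ at rate $\sum_{A\ni x,y}\alpha_A/|A|$. Let $Q_A$ be the orthogonal projection of $\R^V$ onto the vectors that vanish outside $A$ and sum to zero. The generator of the walk is $-\Delta$, where
\begin{equation}
\Delta:=\sum_A\alpha_AQ_A,
\end{equation}
and we write $\lambda(\textsc{rw}(\alpha))$ for its spectral gap. Restricting to functions of one card shows that $\lambda(\textsc{bs}(\alpha))\le\lambda(\textsc{rw}(\alpha))$.

When all blocks have size two, the block shuffle is the interchange process. Equality was then conjectured by Aldous and proved by Caputo, Liggett and Richthammer \cite{CLR}, by removing one site at a time with the help of their octopus inequality. Caputo conjectured that equality holds for every $\alpha$; see \cite[p.~301]{Cesi} and \cite[Conjecture 1.7]{BC}. Beyond graphs, this has been established in the following cases:
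\begin{enumerate}
\item rates depending only on $|A|$, by Bristiel and Caputo \cite{BC};
\item blocks that consist of a common set and at most two further sites, certain tree-like families, and blocks of size at least $n-1$, by Alon, Kozma and Puder \cite{AKP}.
\end{enumerate}

The conjecture belongs to a wider effort to reduce conservative particle systems to one or two particles. Hermon and Salez \cite{HS} showed that comparisons between one-particle Dirichlet forms lift without loss to the zero-range process, and asked what survives for the exclusion and interchange processes; see \cite{AK,Alon} for results in that direction. Their argument freezes all particles but one, and uses the fact that the remaining particle can still visit every site. This fails for cards, since frozen cards are obstacles. More recently, Caputo, Quattropani and Sau \cite{CQS} treated the Kipnis--Marchioro--Presutti model on arbitrary hypergraphs. There, two particles always determine the gap, but one particle may not.

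In this paper we prove Caputo's conjecture under the sole assumption that no block is smaller than a universal constant. Most of the work goes into showing that two cards are never slower than one.

\section{Results}

We say that $\alpha$ is \emph{properly connected} if the blocks other than $V$ itself form a connected hypergraph on $V$.

\begin{theorem}\label{thm:main}
There is a universal constant $k_0$ with the following property. If $\alpha_A=0$ whenever $|A|<k_0$, then
\begin{equation}\label{main}
\lambda(\textsc{bs}(\alpha))=\lambda(\textsc{rw}(\alpha)).
\end{equation}
If moreover $\alpha$ is properly connected, then every eigenfunction of $-\cL$ for this eigenvalue has the form $f(\sigma)=\sum_{i=1}^n\phi_i(\sigma(i))$, where $\Delta\phi_i=\lambda(\textsc{rw}(\alpha))\phi_i$ for each $i$.
\end{theorem}

The constant $k_0$ does not depend on $n$. Blocks of all sizes between $k_0$ and $n$ may occur together, they may be nested or overlap in any way, and their rates may have unrelated orders of magnitude.

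Our first consequence concerns \emph{every} hypergraph. Replace each site $x$ by an urn holding $m(x)$ cards. At rate $\alpha_A$, pool the contents of the urns in $A$ and deal them back uniformly at random. For two urns, this is the Bernoulli--Laplace model with full mixing.

\begin{corollary}[Urns on an arbitrary hypergraph]
Suppose that $m(x)\ge k_0/2$ for all $x\in V$. Then, for any rates $\alpha$, the urn process has the same spectral gap as the walk that jumps from $x$ to $y$ at rate
\[
m(y)\sum_{A\ni x,y}\frac{\alpha_A}{m(A)},\qquad\text{where }m(A):=\sum_{z\in A}m(z).
\]
\end{corollary}

To see this, discard the blocks of size one, which have no effect, and split urn $x$ into $m(x)$ slots. The urn process is a projection of a block shuffle on the slots, to which Theorem \ref{thm:main} applies, and it projects in turn onto the stated walk. The only eigenvalues that the walk on slots adds to those of the walk on urns are the numbers $\sum_{A\ni x}\alpha_A$. Testing with the indicator of $x$ shows that these are at least the gap of the walk on urns.

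We may also forget the labels and keep only colours. This cannot decrease the gap, and a one-card eigenfunction $\phi$ still gives the eigenfunction $\sum_x\phi(x)\one_{\{x\text{ is red}\}}$.

\begin{corollary}[Block exclusion]
Suppose that all blocks have size at least $k_0$, and colour the cards in any way that uses at least two colours. The resulting exclusion process has spectral gap $\lambda(\textsc{rw}(\alpha))$.
\end{corollary}

Finally, give each card a mark in a finite group $G$, and resample this mark uniformly whenever a block containing the card is shuffled. Levhari and Puder \cite{LP} proved that this walk on $G\wr\mathrm{Sym}(V)$ has spectral gap $\lambda(\textsc{bs}(\alpha))$ for every $\alpha$.

\begin{corollary}[Wreath products]
If all blocks have size at least $k_0$, then the block shuffle on $G\wr\mathrm{Sym}(V)$ has spectral gap $\lambda(\textsc{rw}(\alpha))$, for every finite group $G$.
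\end{corollary}

The next two remarks show where the difficulty lies and what remains open.

\begin{remark}[Two cards leave no room]
Split $V$ into $N\ge3$ cells of size $m$, and give rate one to each union of two cells. Then $\lambda(\textsc{rw}(\alpha))=N/2$. The centred indicator that two given cards share a cell is an eigenfunction with eigenvalue $(Nm-1)/(2m-1)$, which tends to $N/2$ as $m\to\infty$. Large blocks therefore give no uniform margin, and an asymptotically sharp estimate cannot prove \eqref{main}. The margin contributed by a block $A$ has relative size $1/|A|-1/n$, and our errors must be measured against it.
\end{remark}

\begin{remark}[Small blocks]
Theorem \ref{thm:main} does not settle the whole conjecture, and we have not computed $k_0$. Some restriction is necessary for its second assertion: on the $4$-cycle with equal rates, the gap is also attained by a genuine two-card eigenfunction. See \cite{BeC} for the study of this eigenspace on graphs.
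\end{remark}

\begin{question}
Can the method below be combined with the octopus inequality so as to allow blocks of size less than $k_0$?
\end{question}

\section{Proofs}

Throughout, $k_0\ge16$, the letter $A$ denotes a block, and
\[
k:=|A|,\qquad \theta_A:=\frac1k-\frac1n,\qquad P_A:=Q_V-Q_A,\qquad \lambda:=\lambda(\textsc{rw}(\alpha)).
\]
We write $\bar z_A$ for the average of $z$ over $A$, and $|\cdot|$ for Euclidean norms.

The spectrum of $-\cL$ is the union of the spectra of $\sum_A\alpha_A(1-S_A)$ in the irreducible representations of $\mathrm{Sym}(V)$. These are indexed by the partitions $\rho$ of $n$ (see \cite{FH}), and we call $\ell:=n-\rho_1$ the \emph{level}. Level $0$ gives the constants. Level $1$ gives the functions $\sum_i\phi_i(\sigma(i))$ with mean-zero $\phi_i$, on which $-\cL$ acts by applying $\Delta$ to each $\phi_i$. Theorem \ref{thm:main} thus reduces to the following claim.
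\begin{quote}
$(\star)$\quad Every eigenvalue $\mu$ at a level $\ell\ge2$ satisfies $\mu\ge\lambda$. The inequality is strict if $\alpha$ is properly connected.
\end{quote}
Section \ref{s:high} deals with $\ell\ge3$, and Sections \ref{s:two}--\ref{s:B} with $\ell=2$.

\subsection{Three cards or more}\label{s:high}

We view an eigenvector as a polynomial and evaluate the eigenvalue equation at a point where this polynomial is largest. This is close in spirit to the use of the hidden model in \cite{CQS}. The following criterion says what has to be checked for each block.

\begin{lemma}[One-card criterion]\label{lm:crit}
Let $(z_x)_{x\in V}$ be vectors in a Euclidean space, with $\sum_xz_x=0$ and $\sum_x|z_x|^2=1$. Set $q_A:=|Q_Az|^2$ and $p_A:=1-q_A$. If
\begin{equation}\label{crit}
0\le a_A\le
\begin{cases}
1-\frac65q_A&\text{when }q_A\le\frac12,\\[2pt]
\frac34p_A+\frac1{50}\theta_A&\text{when }q_A>\frac12,
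\end{cases}
\end{equation}
then $\sum_A\alpha_A(1-a_A)\ge\lambda$. The inequality is strict if $\alpha$ is properly connected.
\end{lemma}

\begin{proof}
Set $h_x:=|z_x|$ and $s:=1+\frac1{10}|Q_Vh|^2\in[1,\frac{11}{10}]$. The Poincar\'e inequality of the walk, applied to $z$ and to $h$, gives
$\lambda s\le\sum_A\alpha_A(q_A+\frac1{10}|Q_Ah|^2)$.
It therefore suffices to prove
\begin{equation}\label{crit2}
q_A+\tfrac1{10}|Q_Ah|^2\le s(1-a_A).
\end{equation}
When $q_A\le\frac12$, this follows from $|Q_Ah|^2\le q_A$. Otherwise, rewrite \eqref{crit2} as $sa_A\le p_A+\frac1{10}|P_Ah|^2$. We have $\sum_{x\in A}h_x^2\ge q_A$ and $P_Ah=Q_V(\bar h_A\one_A+h\one_{A^c})$, while $|Q_V\one_A|=k\sqrt{\theta_A}$. Hence
\[
|P_Ah|\ge\sqrt{\theta_A}\sum_{x\in A}h_x-\sqrt{p_A}\ge\sqrt{\theta_A/2}-\sqrt{p_A},
\]
so that $|P_Ah|^2\ge\theta_A/4-p_A$. Thus $p_A+\frac1{10}|P_Ah|^2\ge\frac9{10}p_A+\frac1{40}\theta_A\ge\frac{11}{10}a_A$. In both cases, \eqref{crit2} is strict if $A\ne V$ and $q_A>0$. Proper connectivity provides such a block.
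\end{proof}

The representation $\rho$ can be realized by multilinear forms $f(u)$ of vectors $u=(u_x)_{x\in V}$ in $\C^n$, with $\mathrm{Sym}(V)$ permuting the arguments. It is spanned by the products, over the columns $(x_1,\dots,x_m)$ of a tableau of shape $\rho$, of the minors $\det(u_{x_j}(i))_{i,j\le m}$. Consequently,
\begin{equation}\label{borel}
f\big((gu_x)_{x\in V}\big)=f(u)\prod_ig_{ii}^{\rho_i}\qquad\text{for every lower triangular }g.
\end{equation}
For $z\in(\C^{n-1})^V$, put $\hat f(z):=f((1,z_x)_{x\in V})$ and $\|z\|:=|Q_Vz|$. The polynomial $\hat f$ determines $f$ and is affine in each $z_x$. By \eqref{borel}, it is homogeneous of degree $\ell$ and depends only on $Q_Vz$.

\begin{lemma}[Averaging a polynomial]\label{lm:poly}
Suppose that $|\hat f(z)|\le\|z\|^\ell$ for all $z$. Then, with $w:=Q_Az$ and $y:=z-w$,
\[
|S_A\hat f(z)|\le\|y\|^\ell+e^\ell\sum_{j=2}^\ell\binom\ell j\|y\|^{\ell-j}\big(e\sqrt{\theta_A}\big)^j\sum_\pi\prod_{c\in\pi}\sum_{x\in A}|w_x|^{|c|},
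\]
where $\pi$ ranges over the permutations of $\{1,\dots,j\}$ without fixed points, and $c$ over the cycles of $\pi$.
\end{lemma}

\begin{proof}
Let $T$ be the symmetric $\ell$-linear form associated with $\hat f$. By the polarization formula, $|T(z^1,\dots,z^\ell)|\le e^\ell\prod_i\|z^i\|$. Moreover, $T$ vanishes when two of its arguments are supported on the same single site. Since $y$ is invariant under $\mathrm{Sym}(A)$, expanding in $w$ gives
\[
S_A\hat f(z)=\sum_{j\le\min(k,\ell)}\binom\ell j\frac{(k-j)!}{k!}\sum_{\substack{x_1,\dots,x_j\in A\\\text{distinct}}}T(y,\dots,y,\one_A\otimes w_{x_1},\dots,\one_A\otimes w_{x_j}).
\]
The indicator that the $x_i$ are distinct equals $\sum_\pi\mathrm{sgn}(\pi)\prod_i\one_{\{x_i=x_{\pi(i)}\}}$, summed over all permutations. Those with a fixed point contribute nothing, because $\sum_xw_x=0$. To conclude, use $\|\one_A\otimes w_x\|=k\sqrt{\theta_A}\,|w_x|$ and $k^j(k-j)!/k!\le e^j$.
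\end{proof}

This will suffice at bounded levels. For high levels we also need a quantitative form of a known fact: a symmetric complex trilinear form attains its norm only at collinear vectors \cite{HKW,CR}.

\begin{lemma}[Symmetric triples]\label{lm:triple}
There is a universal $c_0>0$ such that every symmetric trilinear form $T$ of norm at most $1$ on $\C^n$ satisfies, for all unit vectors $a,b,c$,
\[
|T(a,b,c)|\le1-c_0|aa^*-bb^*|^2.
\]
\end{lemma}

\begin{proof}
Let $M$ be the supremum of $|T(a,b,c)|$ over all such data with $a\perp b$. We claim that $M<1$. We may work in $\C^3$, so by compactness it suffices to rule out $T(a,b,c)=1$. In that case $T(a,\cdot,c)=\langle\cdot,b\rangle$, whence $T(a,a,c)=0$, and likewise $T(b,b,c)=0$. For $x=(\zeta a+\bar\zeta b)/\sqrt2$ with $|\zeta|=1$, we get $T(x,x,c)=1$, and so $T(x,x,\cdot)=\langle\cdot,c\rangle$. As this does not depend on $\zeta$, we must have $T(a,a,\cdot)=T(b,b,\cdot)=0$. Therefore $\langle a,c\rangle=T(a,b,a)=0$, and similarly $\langle b,c\rangle=0$. Now take $x=(\zeta_1a+\zeta_2b+\zeta_3c)/\sqrt3$ with independent uniform phases. The mean of $T(x,x,x)\overline{\zeta_1\zeta_2\zeta_3}$ is $6/3^{3/2}>1$, a contradiction.

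For general $a,b$, adjust a phase so that they equal $e\cos t\pm e'\sin t$, with $e,e'$ orthonormal and $\cos2t=|\langle a,b\rangle|$. Then
\[
T(a,b,c)=\cos2t\;T(e,e,c)+(1-\cos2t)\,T\Big(\frac{e+e'}{\sqrt2},\frac{e-e'}{\sqrt2},c\Big).
\]
Since $|aa^*-bb^*|^2\le4(1-\cos2t)$, we may take $c_0=(1-M)/4$.
\end{proof}

\begin{proof}[Proof of $(\star)$ for $\ell\ge\ell_0$, where $\ell_0$ is a universal constant]
Let $f$ be an eigenvector with eigenvalue $\mu$. Normalize it so that the maximum of $|f|$ over families of unit vectors is $1$, and let $u$ be a maximizer. Evaluating the eigenvalue equation at $u$ gives
\[
\mu\ge\sum_A\alpha_A(1-a_A),\qquad a_A:=|S_Af(u)|.
\]
Set $v_x:=u_xu_x^*$. By \eqref{borel}, $\prod_x|gu_x|\ge\prod_i|g_{ii}|^{\rho_i}$, with equality at the identity. Differentiating there yields $\sum_xv_x=\Diag(\rho)$. Hence
\[
W:=\sum_x|v_x-\bar v_V|^2=n-\frac1n\sum_i\rho_i^2\in[\ell,2\ell].
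\]
We check \eqref{crit} for the vectors $(v_x-\bar v_V)/\sqrt W$, using two bounds on $a_A$.

For the first bound, choose $\lfloor k/3\rfloor$ disjoint triples $(x,x',x'')$ in $A$ such that the sum of the $|v_x-v_{x'}|^2$ is at least $Wq_A/2$. A uniformly random choice achieves this on average. The form $S_Af$ has norm at most $1$ and is symmetric in each triple. Applying Lemma \ref{lm:triple} to one triple after another gives
\begin{equation}\label{first}
a_A\le e^{-c_0\ell q_A/2}.
\end{equation}

For the second bound, adjust phases so that $u_x=(\sqrt{1-m_x},u_x')$ with $|u_x'|^2=m_x$, and set $\xi_x:=\sqrt{1-m_x}\,u_x'$. Then $\sum_xm_x=\ell$. Looking at operator norms and at first columns, we see that $|v_x-\bar v_V|$ is at least each of $\ell/n$, $|m_x-\ell/n|$ and $|\xi_x|$. Thus $m_x=|\xi_x|^2+m_x^2\le5|v_x-\bar v_V|^2$. Since $Wp_A=\sum_{x\notin A}|v_x-\bar v_V|^2+k|\bar v_A-\bar v_V|^2$, we obtain
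\begin{equation}\label{outside}
\sum_{x\notin A}m_x\le10\ell p_A,\qquad k|\bar\xi_A|^2\le2\ell p_A.
\end{equation}
If $m_x\le\frac12$, write $u_x=\sqrt{1-m_x}\,(1,z_x)$. If $m_x>\frac12$, write $u_x$ as a convex combination of $(1,u_x')$ and $-(1,-u_x')$. By multilinearity, $a_A\le|S_A\hat f(z)|$ for some $z$ satisfying
\[
|z_x|^2\le\min(1,2m_x),\qquad|z_x-\xi_x|\le4m_x\qquad(x\in V).
\]
In the notation of Lemma \ref{lm:poly}, \eqref{outside} gives
\[
\|y\|\le|z\one_{A^c}|+k\sqrt{\theta_A}\,|\bar z_A|\le C\big(\sqrt{\ell p_A}+\ell\sqrt{\theta_A}\big).
\]
Also $\sum_x|w_x|^i\le2^i\ell$ for $i\ge2$, so the sum over $\pi$ in that lemma is at most $2^j\ell(\ell+1)\cdots(\ell+j-1)\le(4\ell)^j$. Finally, $|\hat f|\le e^{|\cdot|^2/2}$, and homogeneity improves this to $|\hat f|\le(e/\ell)^{\ell/2}\|\cdot\|^\ell$. Lemma \ref{lm:poly} now yields, for a universal $C$,
\begin{equation}\label{second}
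a_A\le(Ct)^{\ell/2},\qquad t:=p_A+\ell\theta_A.
\end{equation}

When $q_A\le\frac12$, \eqref{first} implies \eqref{crit} as soon as $c_0\ell\ge4$. When $q_A>\frac12$, use \eqref{second} if $Ct\le\frac14$ and \eqref{first} otherwise. This gives $a_A\le4Ct\max(2^{-\ell},e^{-c_0\ell/4})$. For $\ell\ge\ell_0$ this is at most $t/(50\ell)$, and \eqref{crit} holds again.
\end{proof}

\begin{proof}[Proof of $(\star)$ for $3\le\ell<\ell_0$]
This time, normalize the eigenvector so that $|\hat f|\le\|\cdot\|^\ell$, with equality at some $z$ such that $\sum_xz_x=0$ and $|z|=1$. Then $\mu\ge\sum_A\alpha_A(1-a_A)$ with $a_A:=|S_A\hat f(z)|$. Lemma \ref{lm:poly} gives
\[
a_A\le p_A^{3/2}+Cq_A\theta_A\big(\sqrt{p_A}+\sqrt{\theta_A}\big),
\]
where $C$ depends only on $\ell_0$. If $q_A\le\frac12$, then $p_A^{3/2}\le1-1.29\,q_A$. Otherwise $p_A^{3/2}\le0.71\,p_A$, and $C\theta_A\sqrt{p_A}\le0.04\,p_A+7C^2\theta_A^2$. Since $\theta_A\le1/k_0$, condition \eqref{crit} holds when $k_0$ is large enough.
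\end{proof}

\subsection{Two cards: reduction to two inequalities}\label{s:two}

From now on, a \emph{matrix} is a real $V\times V$ matrix whose rows and columns sum to zero, viewed as an operator on $\cV:=Q_V\R^V$. We use the Hilbert--Schmidt norm $\|\cdot\|$ and its inner product, and write $\circ$ for the entrywise product. Put
\[
H:=\Delta-\lambda Q_V,\qquad\Gamma:=\sum_A\alpha_A\theta_AQ_A,
\]
and abbreviate $H(d):=\langle d,Hd\rangle$ and $\Gamma(d):=\langle d,\Gamma d\rangle$ for $d\in\R^V$. The identities below hold for any value of $\lambda$. \emph{The inequalities hold for any $\lambda\ge0$ such that $H\succeq0$.} For a matrix $Z$, set
\[
\cC(Z):=\sum_A\alpha_A\|[Q_A,Z]\|^2,\qquad E(Z):=\tr(HZ^\top Z)+\tfrac12\cC(Z),\qquad\cG(Z):=\tr(\Gamma Z^\top Z).
\]
These three quantities are non-negative. On symmetric matrices, and on antisymmetric ones, $E$ is the quadratic form associated with
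\[
E(X,Z):=\sum_A\alpha_A\langle X-P_AXP_A,Z\rangle-\lambda\langle X,Z\rangle.
\]
This form describes two particles that use the same blocks but may share a site.

Let $u_A:=Q_V\one_A/\sqrt k$, so that $|u_A|^2=k\theta_A$. For a symmetric matrix $X$ with diagonal $d_X\in\R^V$, set
\[
\tau_A(X):=\tr(Q_AX),\qquad g_A(X):=\langle u_A,Xu_A\rangle.
\]
We will often use that $\tau_A(X)+g_A(X)=\sum_{x\in A}X_{xx}$ and $|g_A(X)|\le k\theta_A\|X\|_\op$.

There are two representations at level $2$: the antisymmetric matrices, and the symmetric matrices with zero diagonal. Permutations act by conjugation. For $F$ in either space, we must show that
\[
\Phi(F):=\sum_A\alpha_A\|F-S_AF\|^2-\lambda\|F\|^2
\]
is non-negative. Comparing entries gives $S_AF=P_AFP_A$ in the antisymmetric case, so that $\Phi(F)=E(F)\ge0$. In the symmetric case, it gives $S_AF=P_AFP_A+\frac{\tau_A(F)}{k-1}Q_A$, so that
\begin{equation}\label{phi}
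\Phi(F)=E(F)-\sum_A\frac{\alpha_A}{k-1}\tau_A(F)^2.
\end{equation}
The last sum is the cost of the exclusion rule. We will reduce it by filling in the diagonal of $F$.

For $d\in\R^V$, let $\wt d:=Q_V\Diag(d)Q_V$. Its diagonal is $(1-\frac2n)d+\frac1n\bar d_V\one$. Hence every symmetric matrix can be written as $Z=Z^\circ+\wt{D_Z}$, where $Z^\circ$ has zero diagonal and
\begin{equation}\label{DZ}
D_Z:=\frac n{n-2}\Big(d_Z-\frac{\tr Z}{n(n-1)}\one\Big).
\end{equation}
In particular, $\|Z^\circ\|_\op\le3\|Z\|_\op$. Introduce two bilinear forms on symmetric matrices:
\begin{align*}
\Sigma(X,Z)&:=\sum_A\frac{\alpha_A}{k-1}\tau_A(X)\tau_A(Z)-\frac\lambda{n-1}\tr X\tr Z+\frac n{n-2}\langle d_X,Hd_Z\rangle,\\
\beta(X,Z)&:=\sum_A\frac{\alpha_A}k\tau_A(X)g_A(Z).
\end{align*}
We write $\Sigma(X)$ for $\Sigma(X,X)$, and $w_x:=\sum_{A\ni x}\alpha_A-\lambda$.

\begin{lemma}[Main identities]
For symmetric matrices $X,Z$ and $d\in\R^V$,
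\begin{align}
\Sigma(X,\wt d)&=E(X,\wt d)=\sum_xw_xX_{xx}d_x-\sum_A\alpha_Ag_A(X)\bar d_A,\label{id1}\\
\Phi(X^\circ)&=E(X)-\Sigma(X),\label{id2}\\
\Sigma(X,Z)&=E(X,\wt{D_Z})-\sum_A\frac{\alpha_A}{k-1}\tau_A(X)g_A(Z^\circ).\label{id3}
\end{align}
Moreover, the form $\Sigma_0(X,Z):=E(X,\wt{d_Z})-\beta(X,Z)$ is symmetric, and
\begin{equation}\label{id4}
\Big(1-\frac1n\Big)\Sigma(X)=\Sigma_0(X,X)+\sum_A\frac{\alpha_A\theta_A}{k-1}\tau_A(X)^2+\frac{H(d_X)}{n-2}.
\end{equation}
\end{lemma}

\begin{proof}
The diagonal of $P_AXP_A$ equals $g_A(X)/k$ on $A$, and $d_X$ elsewhere. This gives the formula for $E(X,\wt d)$. The same expression for $\Sigma(X,\wt d)$ follows on inserting $\tau_A(\wt d)=(k-1)\bar d_A$, $\tr\wt d=(n-1)\bar d_V$ and
\[
\langle d_X,Hd\rangle=\sum_xw_xX_{xx}d_x-\sum_A\alpha_A\big(\tau_A(X)+g_A(X)\big)\bar d_A+\lambda\bar d_V\tr X.
\]
Thus $E-\Sigma$ is unchanged when $X$ is replaced by $X^\circ$, and \eqref{id2} follows from \eqref{phi}. For \eqref{id3}, split $Z=Z^\circ+\wt{D_Z}$ and use $\tau_A(Z^\circ)=-g_A(Z^\circ)$. Finally, \eqref{id1} shows that
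\[
\Sigma_0(X,Z)=\sum_A\frac{\alpha_A}k\tau_A(X)\tau_A(Z)-\frac\lambda n\tr X\tr Z+\langle d_X,Hd_Z\rangle,
\]
which implies the last two assertions.
\end{proof}

We can now state the two inequalities on which the proof rests. The first involves the margin
\[
\Psi(F):=\sum_A\alpha_A\theta_A\|F-S_AF\|^2.
\]

\begin{proposition}[Recovering the margin]\label{pr:A}
There is a universal constant $C_*\ge1$ such that every symmetric matrix $G$ satisfies
\[
\Big(1-\frac1n\Big)\Sigma(G)+\Psi(G^\circ)\le C_*E(G)+\frac18\cG(G).
\]
\end{proposition}

\begin{proposition}[Choosing the diagonal]\label{pr:B}
For each $\eps>0$, the following holds when $k_0$ is large enough in terms of $\eps$ alone. For every symmetric matrix $G$, there is $D\in\R^V$ such that
\[
\Sigma(G-\wt D)\le\eps\big(E(G)+\cG(G)\big).
\]
\end{proposition}

\begin{proof}[Proof of $(\star)$ for $\ell=2$]
Let $F$ be symmetric with zero diagonal, and suppose that $\Phi(F)\le0$. Set $\delta:=1/(8C_*)$. Consider the rates $\alpha_A':=(1+\delta\theta_A)\alpha_A$ with the \emph{same} $\lambda$, and mark the corresponding objects by a prime. Then $H'=H+\delta\Gamma\succeq0$, and
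\[
\Phi'(F)\le\delta\Psi(F),\qquad E'\ge E+\delta\cG,\qquad\cG'\le2\cG\le\frac2\delta E'.
\]
Let $G$ minimize $E'$ among the symmetric matrices with $G^\circ=F$. Proposition \ref{pr:B}, applied to $\alpha'$ with $\eps=\delta/6$, provides $D$ such that $\Sigma'(G-\wt D)\le\frac12E'(G)$. By \eqref{id2} and minimality,
\[
\Phi'(F)=E'(G-\wt D)-\Sigma'(G-\wt D)\ge\tfrac12E'(G)\ge0.
\]
Consequently $E(G)+\delta\cG(G)\le2\delta\Psi(F)$. On the other hand, $\Sigma(G)=E(G)-\Phi(F)\ge0$, so Proposition \ref{pr:A} gives
\[
\Psi(F)\le\big(2C_*\delta+\tfrac14\big)\Psi(F)=\tfrac12\Psi(F).
\]
Hence $\Psi(F)=0$, and $\Phi(F)=\Phi'(F)\ge0$. If $\alpha$ is properly connected, then $\Psi(F)=0$ makes $F$ invariant under $\mathrm{Sym}(V)$, which forces $F=0$.

It remains to prove strictness in the antisymmetric case. Suppose that $F\ne0$ is antisymmetric and $E(F)=0$. Then $HF=0$, and $F$ commutes with every $Q_A$. For blocks $A$ and $B$, the range of $Q_AQ_BP_A$ is $F$-invariant and lies in the span of $Q_A\one_B$. An antisymmetric matrix vanishes on every invariant line, so $Q_AQ_BP_AF=0$. The projections $Q_A$ therefore commute on the range of $F$, and have a common unit eigenvector $z$ there. It satisfies $q_A\in\{0,1\}$ and $\sum_A\alpha_Aq_A=\lambda$. By Lemma \ref{lm:crit} with $a_A=p_A$, the rates are not properly connected.
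\end{proof}

\subsection{Matrix estimates}\label{s:tools}

We begin with three elementary facts. First, let $G$ be symmetric, and let $(f_i)$ be functions such that $\sum_i|f_i(s)-f_i(t)|^2\le L^2|s-t|^2$ on its spectrum. Writing commutators in an eigenbasis of $G$ gives the classical bound
\begin{equation}\label{lip}
\sum_i\|[Q_A,f_i(G)]\|^2\le L^2\|[Q_A,G]\|^2.
\end{equation}
If also $\sum_if_i(t)^2\le L^2t^2$, we call the family \emph{$L$-regular}. In that case,
\begin{equation}\label{lip2}
\sum_iE(f_i(G))\le L^2E(G),\qquad\sum_i\cG(f_i(G))\le L^2\cG(G).
\end{equation}
Second, $\|Q_AZ\|^2-\|ZQ_A\|^2=\|Q_AZP_A\|^2-\|P_AZQ_A\|^2$ for every matrix $Z$, so that
\begin{equation}\label{transp}
\cG(Z^\top)\le\cG(Z)+\cC(Z)/k_0.
\end{equation}
Third, suppose that the rows of $Z$ have norm at most $r$ and that $\|T\|_\op\le1$. Since $|Q_Ad|^2=\frac1{2k}\sum_{x,y\in A}(d_x-d_y)^2$, the diagonal $d$ of $ZTZ^\top$ satisfies
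\begin{equation}\label{rows}
\|d\|_\infty\le r^2,\qquad\Gamma(d)\le4r^2\cG(Z^\top).
\end{equation}

For $B\subseteq V$, put $\gamma(B):=\sum_A\alpha_A\theta_A|A\cap B|$. Note that $\Gamma(\one_B)\le\gamma(B)$. Also $\gamma(\{x\})\le w_x$, because $0\le H_{xx}=(1-\frac1n)w_x-\gamma(\{x\})$.

\begin{lemma}[Testing against a diagonal]
For every matrix $Z$ and all $d,D\in\R^V$,
\begin{align}
\cC(\wt d)&=2\Gamma(d),\label{d0}\\
|E(\wt d,\wt D)|&\le2\|d\|_\infty\sum_xw_x|D_x|,\label{d1}\\
|E(ZZ^\top,\wt d)|&\le2\|d\|_\infty E(Z)+2\sum_A\frac{\alpha_A}{\sqrt k}\|[Q_A,Z]\|\,|Q_Ad|\,|Z^\top u_A|\label{d2}\\
&\le2\|d\|_\infty E(Z)+3\|Z\|_\op\sqrt{E(Z)\Gamma(d)}.\label{d3}
\end{align}
\end{lemma}

\begin{proof}
For $\phi\in\cV$, the vector $P_A\phi$ is constant on $A$, with value $\langle u_A,\phi\rangle/\sqrt k$. Hence
\begin{equation}\label{rankone}
Q_A\wt dP_A=k^{-1/2}(Q_Ad)u_A^\top,
\end{equation}
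which gives \eqref{d0}. The bound \eqref{d1} follows from \eqref{id1} and $\gamma(\{x\})\le w_x$. Next, omitting the subscript $A$,
\[
E(ZZ^\top,\wt d)-\tr(HZ^\top\wt dZ)=\sum_A\alpha_A\big[\langle ZP,\wt dZP\rangle-\langle PZ,\wt dPZ\rangle\big].
\]
Write $ZP=PZP+QZP$ and $PZ=PZP+PZQ$. The bracket becomes
\[
\langle QZP,\wt d\,QZP\rangle-\langle PZQ,\wt d\,PZQ\rangle+2\langle QZP,Q\wt dPZP\rangle.
\]
The first two terms together have modulus at most $\|d\|_\infty\|[Q,Z]\|^2$. Applying \eqref{rankone} to the third proves \eqref{d2}, and \eqref{d3} follows by Cauchy--Schwarz.
\end{proof}

By the Schur product theorem, $\tr(H(X\circ X))\ge0$ whenever $X\succeq0$. The next lemma turns this into a lower bound on $\beta$.

\begin{lemma}[Schur square]\label{lm:schur}
Every symmetric matrix $X$ satisfies
\[
\tr\big(H(X\circ X)\big)+\cG(X)-\beta(X,X)\le E(X,\wt{d_X})+\cC(X)/k_0.
\]
\end{lemma}

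\begin{proof}
By the definition of $H$ and by \eqref{id1},
\[
\tr\big(H(X\circ X)\big)-E(X,\wt{d_X})=\frac\lambda n\|X\|^2+\sum_A\frac{\alpha_A}k\Big(\tau_A(X)g_A(X)+g_A(X)^2-\sum_{x,y\in A}X_{xy}^2\Big).
\]
Now $\sum_{x,y\in A}X_{xy}^2\ge g_A(X)^2+\|Q_AXQ_A\|^2$, and $\lambda\|X\|^2\le\sum_A\alpha_A\|Q_AX\|^2$ since $H\succeq0$. The right-hand side is therefore at most $\beta(X,X)-\cG(X)+\sum_A\frac{\alpha_A}k\|Q_AXP_A\|^2$.
\end{proof}

The eigenvalues of $G$ may span many orders of magnitude. To handle this, we split $G$ into spectral scales, and use the symmetry of $\Sigma$ and $\Sigma_0$ to put the larger scale in the first argument, as in Bony's paraproduct \cite{Bony}.

Fix an integer $J\ge1$ and $s_0>0$. Let $s_i:=2^{Ji}s_0$ for $i\in\mathbb Z$, and $\chi(t):=\min(1,(2-|t|)_+)$. Define
\[
f_i(t):=t\big(\chi(2t/s_i)-\chi(2t/s_{i-1})\big),\qquad y_i(t):=\chi(t/s_i)-\chi(4t/s_{i-1}).
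\]
The function $f_i$ is supported in $\{s_{i-1}/2\le|t|\le s_i\}$, where $y_i=1$. We have $0\le y_i\le1$, and at most four of the $y_i$ are non-zero at any point. The families $(f_i)$ and $(s_iy_i)$ are $C_J$-regular, where $C_J$ denotes a constant depending only on $J$. Given a symmetric matrix $G$, put $X_i:=f_i(G)$ and $Y_i:=y_i(G)$. Only finitely many of these are non-zero, and
\begin{equation}\label{squares}
G=\sum_iX_i,\qquad X_i=Y_iX_iY_i=s_i\big(U_{i,+}^2-U_{i,-}^2\big),\qquad U_{i,\pm}:=\tfrac12(Y_i\pm X_i/s_i).
\end{equation}
Let $(e_x)$ be the canonical basis of $\R^V$. For a threshold $r\in[2k_0^{-1/2},1]$, define the \emph{bad sites} and the truncated diagonal at scale $i$ by
\[
B_i:=\{x\colon|Y_ie_x|>r\},\qquad c_i:=\one_{B_i^c}\,d_{X_i}.
\]

\begin{lemma}[Summing over scales]\label{lm:scales}
We have $\|c_i\|_\infty\le r^2s_i$ and $\Gamma(c_i)\le9r^2s_i^2\cG(Y_i)$. Every block satisfies
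\begin{equation}\label{bad}
\sum_{x\in A\cap B_i}|Y_ie_x|^2\le4\|Y_iQ_A\|^2.
\end{equation}
Moreover, if $h_i=\sum_{j\le i}\eps_{ij}(c_j+\kappa_j\one)$ with $|\eps_{ij}|\le2$ and $|\kappa_j|\le r^2s_j$, then
\begin{equation}\label{para}
\sum_i|E(X_i,\wt{h_i})|\le C_J\,r\Big(E(G)+\sqrt{E(G)\cG(G)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from $X_i=Y_iX_iY_i$. Fix a block $A$ and $x\in A$, and set
\[
a_i:=|Y_iQ_Ae_x|,\qquad b_i:=|Y_iu_A|/\sqrt k,\qquad m:=|GQ_Ae_x|.
\]
Then $b_i\le r/2$, $\sum_ib_i^2\le r^2$ and $\sum_is_i^2a_i^2\le C_Jm^2$. Since $e_x=Q_Ae_x+\one_A/k$, the numbers $a_i$ and $|Y_ie_x|$ differ by at most $b_i$.

If $x\in B_i$, it follows that $a_i\ge\frac12|Y_ie_x|\ge b_i$. This proves \eqref{bad}, and also gives $|g_A(X_i)|/k\le s_ia_ib_i$. If $x\notin B_i$, then $a_i\le2r$ and $|(X_i)_{xx}-g_A(X_i)/k|\le s_i(a_i^2+2a_ib_i)$. In both cases,
\begin{equation}\label{pointwise}
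|c_i(x)-g_A(X_i)/k|\le s_i\min(a_i,2r)^2+2s_ia_ib_i.
\end{equation}
The right-hand side is at most $3rs_ia_i$, which gives the bound on $\Gamma(c_i)$.

The sum over $i$ of the right-hand side of \eqref{pointwise} is at most $C_Jrm$. For the first term, use $a_i\le C_Jm/s_i$ and sum two geometric series. For the second, use Cauchy--Schwarz. Hence $|Q_Ah_i|\le C_Jr\|GQ_A\|$ uniformly in $i$, and clearly $\|h_i\|_\infty\le8r^2s_i$. Now apply \eqref{d2} to $U_{i,\pm}$. Using \eqref{lip}, \eqref{lip2} and $\sum_i|U_{i,\pm}u_A|^2\le4k\theta_A$, we bound the left-hand side of \eqref{para} by
\[
C_Jr^2E(G)+C_Jr\sum_A\alpha_A\sqrt{\theta_A}\,\|[Q_A,G]\|\,\|GQ_A\|.
\]
Another application of Cauchy--Schwarz finishes the proof.
\end{proof}

\subsection{Recovering the margin}\label{s:A}

\begin{proof}[Proof of Proposition \ref{pr:A}]
Write $R:=E(G)+\sqrt{E(G)\cG(G)}$. Let $(\phi_a)$ be an orthonormal eigenbasis of $G$ in $\cV$, with eigenvalues $(t_a)$, and set
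\[
\nu_{ab}:=\sum_A\frac{\alpha_A}k|Q_A\phi_a|^2\langle u_A,\phi_b\rangle^2\ge0.
\]
Then $\beta(f(G),h(G))=\sum_{a,b}\nu_{ab}f(t_a)h(t_b)$ and $\cG(f(G))=\sum_{a,b}\nu_{ab}f(t_a)^2$ for all functions $f,h$.

Use the decomposition above with $J=s_0=r=1$, so that there are no bad sites. Put $z_i:=f_i+2\sum_{j<i}f_j$. By symmetry, $\Sigma_0(G,G)=\sum_i\Sigma_0(X_i,z_i(G))$, so \eqref{para} yields
\begin{equation}\label{A1}
\Sigma_0(G,G)+\sum_{a,b}\nu_{ab}K(t_a,t_b)\le CR,\qquad K(t,t'):=\sum_if_i(t)z_i(t').
\end{equation}
We have $K(t,t)=t^2$ and $\sum_i|f_i(t)|=|t|$. The functions $z_i$ are uniformly Lipschitz and bounded by $2s_i$, and $s_i\le4|t|$ when $f_i(t)\ne0$. Hence, for a universal $C_0\ge2$,
\begin{equation}\label{A2}
K(t,t')\ge t^2-C_0|t|\min(|t|,|t'-t|).
\end{equation}

We compensate for the pairs with $t'$ far from $t$ by means of Lemma \ref{lm:schur}. Let $\eta:=1/(32C_0)$. By dilating and reflecting one smooth bump, choose functions $\zeta_j$ with $\sum_j\zeta_j^4=1$ on $\R\setminus\{0\}$, each supported in an interval $\pm[\sigma_j,(1+\eta)\sigma_j]$. Put $\omega_j(t):=|t|\zeta_j(t)^2$ and $W_j:=\omega_j(G)$. The families $(\omega_j)$ and $(\sqrt{\sigma_j\omega_j})$ are regular, with a universal constant. Applying \eqref{d3} and \eqref{rows} to $Z=(W_j/\sigma_j)^{1/2}$, and summing with \eqref{lip2}, we get
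\[
\sum_j\Big(|E(W_j,\wt{d_{W_j}})|+\cC(W_j)\Big)\le CR.
\]
Let $K'(t,t'):=\sum_j\omega_j(t)\omega_j(t')\ge0$. Since $H\succeq0$ and $d_G=\sum_at_a\phi_a^2$,
\[
\sum_j\tr\big(H(W_j\circ W_j)\big)=\sum_{a,b}K'(t_a,t_b)H(\phi_a\phi_b)\ge\sum_at_a^2H(\phi_a^2)\ge\frac{H(d_G)}{n-1}.
\]
Summing Lemma \ref{lm:schur} over the $W_j$ thus gives
\begin{equation}\label{A3}
\frac{H(d_G)}{n-1}+\sum_{a,b}\nu_{ab}\big(t_a^2-K'(t_a,t_b)\big)\le CR.
\end{equation}
Now $K'(t,t')\le|tt'|$, and $K'(t,t')=0$ when $|t'-t|>\eta|t|$. Together with \eqref{A2}, this shows that for all $t,t'$,
\[
K(t,t')+C_0\big(t^2-K'(t,t')\big)\ge(1-2C_0\eta)t^2=\tfrac{15}{16}t^2.
\]
Add $C_0$ times \eqref{A3} to \eqref{A1} and use \eqref{id4}. The result is
\[
\Big(1-\frac1n\Big)\Sigma(G)+\cG(G)-\sum_A\frac{\alpha_A\theta_A}{k-1}\tau_A(G)^2\le CR+\frac1{16}\cG(G).
\]
Finally, \eqref{id2} for a single block and $\lambda=0$ gives
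\[
\|G^\circ-S_AG^\circ\|^2\le\|GQ_A\|^2+\tfrac12\|[Q_A,G]\|^2-\frac{\tau_A(G)^2}{k-1}.
\]
Multiplying by $\alpha_A\theta_A$ and summing, we conclude that $(1-\frac1n)\Sigma(G)+\Psi(G^\circ)\le CR+\frac1{16}\cG(G)$. Since $CR\le C_*E(G)+\frac1{16}\cG(G)$ for a suitable $C_*$, the proposition follows.
\end{proof}

\subsection{Choosing the diagonal}\label{s:B}

The idea is to erase, at each scale, the diagonal entries at the bad sites.

\begin{proof}[Proof of Proposition \ref{pr:B}]
Write $N:=E(G)+\cG(G)$, and fix two integers $J,L\ge1$. The constant $C$ may depend on $J$ and $L$. The notation $o(N)$ refers to $k_0\to\infty$ with $J,L$ fixed, and is uniform in all other data.

\emph{Step 1: parameters.} As $s_0$ ranges over $\{1,2,4,\dots,2^{J-1}\}$, the numbers $s_{i-1}$ run once through all powers of $2$. The average of $\sum_is_{i-1}|f_i(t)|$ over these choices is therefore at most $4t^2/J$. We fix $s_0$ so that
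\begin{equation}\label{offset}
\sum_is_{i-1}\tr(\Gamma|X_i|)\le\frac4JN,\qquad\text{where }|X_i|:=|f_i|(G).
\end{equation}
Next, let $r$ range over the powers of $2$ in $[k_0^{-1/4},k_0^{-1/8}]$. Summing a geometric series and applying \eqref{bad} to the smallest threshold gives $\sum_rr^2\gamma(B_i)\le6\cG(Y_i)$. By \eqref{lip2}, we can fix $r$ so that $r^2\sum_is_i^2\gamma(B_i)\le CN/\log k_0$.

Let $\Pi_i$ be the orthogonal projection onto the range of $Y_i$, and set
\[
\mathsf e_i:=E(Y_i)+E(X_i/s_i)+\gamma(B_i),\qquad\mathsf g_i:=\tr(\Gamma\Pi_i)\ge\cG(Y_i).
\]
Then $r^2\sum_is_i^2\mathsf e_i=o(N)$ and $\sum_is_i^2\mathsf g_i\le C_JN$. Call a quantity attached to scale $i$ \emph{negligible} if its modulus is at most
\[
Cs_i^2\big(r^2\mathsf e_i+r\sqrt{\mathsf e_i\mathsf g_i}+r^2\mathsf g_i\big).
\]
Negligible quantities sum over $i$ to $o(N)$. We will repeatedly use $k_0^{-1/2}\le r^2$.

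Define
\[
D_i:=\frac n{n-2}\one_{B_i}d_{X_i},\qquad G_i:=X_i-\wt{D_i},\qquad D:=\sum_iD_i.
\]
Then $G_i^\circ=X_i^\circ$, and \eqref{DZ} gives
\begin{equation}\label{DGi}
D_{G_i}=\frac n{n-2}(c_i+\kappa_i\one),\qquad|\kappa_i|\le s_i/n\le r^2s_i.
\end{equation}
Moreover, by \eqref{id1} and \eqref{d3},
\begin{equation}\label{mass}
\sum_xw_x|D_i(x)|\le2s_i\sum_{x\in B_i}w_x(Y_i^2)_{xx}\le2s_i\Big(E\big(Y_i^2,\wt{\one_{B_i}}\big)+\gamma(B_i)\Big)\le Cs_i\mathsf e_i.
\end{equation}
With $G_{<i}:=\sum_{j<i}G_j$, the quantity to be bounded is
\begin{equation}\label{split}
\Sigma(G-\wt D)=2\sum_i\Sigma(G_i,G_{<i})+\sum_i\Sigma(G_i).
\end{equation}

\emph{Step 2: different scales.} Put $h_i:=D_{G_{<i}}$. By \eqref{id3},
\[
\Sigma(G_i,G_{<i})=E(X_i,\wt{h_i})-E(\wt{D_i},\wt{h_i})-\sum_A\frac{\alpha_A}{k-1}\tau_A(G_i)g_A(G_{<i}^\circ).
\]
The first terms sum to $o(N)$, by \eqref{DGi} and \eqref{para}. The second term is negligible, by \eqref{d1} and \eqref{mass}. For the third, note that $|g_A(G_{<i}^\circ)|\le3s_{i-1}k\theta_A$. For $x\in A$ we have $|(X_i)_{xx}|\le2(Q_A|X_i|Q_A)_{xx}+2s_i/k$, and so
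\[
|\tau_A(G_i)|\le5\tau_A(|X_i|)+4s_i|A\cap B_i|/k.
\]
The last summand gives a negligible contribution. Using \eqref{offset} for the other one, we obtain
\begin{equation}\label{cross}
\sum_i\Sigma(G_i,G_{<i})\le\frac{120}JN+o(N).
\end{equation}

\emph{Step 3: removing the bad sites at one scale.} Fix $i$, and rescale so that $s_i=1$. Drop the index from $X_i,Y_i,B_i,\Pi_i,\mathsf e_i,\mathsf g_i$. Set
\[
\psi:=\one_{B^c},\qquad Z:=\wt\psi Y,\qquad X':=ZXZ^\top=\wt\psi X\wt\psi.
\]
The matrix $Z$ is obtained from $Y$ by replacing the rows in $B$ by zero and then subtracting the mean row. Its rows thus have norm at most $2r$. Also $Z^\top Z\preceq Y^2$, and $\cC(Z)+\cC(X')\le C\mathsf e$ by \eqref{d0} and the Leibniz rule.

Call a vector $d$ \emph{small} if $\|d\|_\infty\le Cr^2$ and $\Gamma(d)\le Cr^2(\mathsf g+r^2\mathsf e)$. Call a matrix $U$ \emph{controlled} if $U^\top U\preceq CY^2$ and $\cC(U)\le C\mathsf e$. A controlled matrix has $E(U)\le C\mathsf e$, and $\cG(U^\top)\le C(\mathsf g+r^2\mathsf e)$ by \eqref{transp}. Hence \eqref{d3} and \eqref{rows} give two rules.
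\begin{enumerate}
\item[(a)] If $U$ is controlled and $d$ is small, then $E(UU^\top,\wt d)$ is negligible.
\item[(b)] If $U$ is controlled, its rows have norm at most $Cr$, and $\|T\|_\op\le1$, then the diagonal of $UTU^\top$ is small.
\end{enumerate}
The matrices $U_{i,\pm}$ and $\wt\psi U_{i,\pm}$ are controlled. So, for small $d$, both $E(X,\wt d)$ and $E(X',\wt d)$ are negligible by \eqref{squares} and (a). The same holds for $E(\wt{D_i},\wt d)$, by \eqref{d1} and \eqref{mass}. The vectors $d_{X'}$ and $D_{X'}$ are small by (b), and $D_{G_i}$ is small by \eqref{DGi} and Lemma \ref{lm:scales}.

Consider the remainder
\[
R:=G_i-X'=Q_V\big(X-\Diag(\psi)X\Diag(\psi)-\Diag(D_i)\big)Q_V.
\]
The array in parentheses has diagonal $-\frac2{n-2}\one_Bd_X$. Since $\|X\|_\op\le1$, the sum of its entries over $A\times A$ has modulus at most $2\sqrt{k|A\cap B|}+2|A\cap B|$. As $|A\cap B|$ is an integer, it follows that
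\[
|\tau_A(R)|\le C|A\cap B|/\sqrt k\le Cr^2|A\cap B|.
\]
By \eqref{id3}, the difference $\Sigma(G_i)-\Sigma(X')=\Sigma(R,G_i+X')$ is therefore negligible.

Next, apply \eqref{id3} to $\Sigma(X')$. Replacing $g_A(X'^\circ)/(k-1)$ by $g_A(X')/k$ changes it by at most $Cr^2\theta_A$, while $\sum_A\alpha_A\theta_A|\tau_A(X')|\le\cG(Z^\top)$. Thus $\Sigma(X')+\beta(X',X')$ is negligible too. Lemma \ref{lm:schur} now gives
\begin{equation}\label{step3}
\Sigma(G_i)\le-\tr\big(H(X'\circ X')\big)+\text{negligible}.
\end{equation}

\emph{Step 4: domination by a near-projection.} For $\eta\in\{2^{-1},\dots,2^{-L}\}$, set
\[
U:=Z(Z^\top Z+\eta)^{-1/2},\qquad U':=\sqrt\eta\,Z(Z^\top Z+\eta)^{-1},\qquad W:=UU^\top=ZZ^\top(ZZ^\top+\eta)^{-1}.
\]
By \eqref{lip} and the Leibniz rule, $U$ and $U'$ are controlled. The rows of $U$ have norm at most $Cr$. We have $\pm X'\preceq ZZ^\top\preceq2W$, so the Schur product theorem gives
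\[
8\,W\circ W+2\,X'\circ X'=(2W+X')\circ(2W+X')+(2W-X')\circ(2W-X')\succeq0.
\]
Hence $-\tr(H(X'\circ X'))\le4\tr(H(W\circ W))$.

Apply Lemma \ref{lm:schur} to $W$. Its right-hand side is negligible, by (a), (b) and $\cC(W)\le C\mathsf e$. Since $0\preceq W\preceq Q_V$, we also have
\[
\beta(W,W)-\cG(W)\le\tr\big(\Gamma(W-W^2)\big)=\cG(U'^\top).
\]
By \eqref{transp}, we arrive at
\[
\tr\big(H(W\circ W)\big)\le\tr\big(\Gamma\,\varphi_\eta(Z^\top Z)\big)+\text{negligible},\qquad\varphi_\eta(t):=\frac{\eta t}{(t+\eta)^2}.
\]
Now $\sum_\eta\varphi_\eta\le4$ and $\varphi_\eta(0)=0$, and the range of $Z^\top Z$ lies in that of $Y$. Thus $\sum_\eta\varphi_\eta(Z^\top Z)\preceq4\Pi$. Averaging over $\eta$ in \eqref{step3} and restoring the scale, we get
\begin{equation}\label{same}
\Sigma(G_i)\le\frac{16}Ls_i^2\mathsf g_i+\text{negligible}.
\end{equation}

Inserting \eqref{cross} and \eqref{same} into \eqref{split} gives
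\[
\Sigma(G-\wt D)\le\Big(\frac{240}J+\frac{C_J}L\Big)N+o(N).
\]
Choose first $J$, then $L$, and finally $k_0$ large enough. This proves the proposition, and with it Theorem \ref{thm:main}.
\end{proof}

\end{document}
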